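# Spontaneous formation of singularities on weakly stable shock fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Majda and Rosales predicted in 1983, by formal asymptotics, that a small smooth perturbation of a weakly stable shock can make the front itself lose regularity in finite time. They proposed this as the origin of spontaneous Mach stems. We prove that this breakdown occurs in the full two-dimensional Euler equations, for an open set of shocks and equations of state. The curvature of the front blows up at one point, the solution is smooth everywhere else, and the singularity is described by a self-similar solution of the nonlocal Majda–Rosales equation.

## 1. Introduction

Consider the two-dimensional Euler equations for $U=(p,\mathbf u,s)$, with a smooth enthalpy $H(p,s)$. Put $\tau=1/\varrho=H_p$, $c^2=-\tau^2/H_{pp}$ and $\Gamma=c^2H_{ps}/(\tau H_s)$. As in [CW2] we assume the Bethe–Weyl inequalities
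$$p,\ H_p,\ H_s,\ -H_{pp},\ H_{ps},\ H_{ppp}>0 .$$
Fix a planar Lax shock on $x_2=0$, with upstream state $\bar U^-$ in $x_2<0$ and downstream state $\bar U^+$ in $x_2>0$. Upstream quantities carry the index $0$. The normal velocities are $v_0>v>0$. With $\mathsf M=v/c<1$ and $\nu=\tau_0/\tau-1$, the shock is *weakly stable* if
$$\frac1{1+\Gamma}<\mathsf M^2\nu<\frac{1+\mathsf M}{\Gamma}.\tag{1.1}$$
The linearized front then carries neutral waves. We work in a frame where one family of them is at rest, so that the tangential velocity is the number $V>0$ of §2.1. We write $x=x_1$.

For a front $x_2=\psi(t,x)$, the asymptotics of [MR1] give for $\varsigma\approx\psi_x$ the equation
$$\varsigma_t+\mathsf a\,\varsigma\varsigma_x+\mathsf b\,\mathcal N(\varsigma,\varsigma)=0,\qquad \mathcal N(f,g)(x)=\int_0^\infty f'(x-y)\,g'(x-\beta y)\,dy .\tag{1.2}$$
The constants $\mathsf a,\mathsf b$ and $\beta\in(0,1)$ are defined in §2. So is $\mathsf g$, the steepening coefficient of the sound wave emitted by the front.

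### Previous results

- Majda [Ma] proved short-time existence of uniformly stable shocks. Coulombel and Secchi [CS] proved it for weakly stable isentropic shocks.
- Majda and Rosales [MR1, MR2] derived (1.2) and observed wave breaking numerically. Gardner [G] studied this model equation analytically. I claim no novelty for breakdown in the model as such.
- Coulombel and Williams [CW1] proved local well-posedness of the amplitude equation and built approximate solutions of weakly stable quasilinear boundary problems. They left open the existence of nearby exact solutions. Amplification has been justified for semilinear problems [CGW]; see [W, K] for obstacles in the quasilinear case.
- In [CW2] they constructed steady Mach stems near any shock satisfying (1.1). There the singularity is present at all times.

To my knowledge, the Majda–Rosales breakdown has not been proved for any solution of the Euler equations.

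### Results

Suppose $\mathsf a\ne0$ and put $\varepsilon=\mathsf b/\mathsf a$. A *profile* is a pair $\kappa\in(1,2)$, $0\not\equiv\Sigma\in C^\infty(\mathbb R)$ such that, with $\alpha=1-1/\kappa$,
$$(\kappa z+\Sigma)\Sigma'-(\kappa-1)\Sigma+\varepsilon\mathcal N(\Sigma,\Sigma)=0,\qquad |\Sigma^{(j)}|\le C_j\langle z\rangle^{\alpha-j},\tag{1.3}$$
and such that $Q=\kappa z+\Sigma$ has exactly one zero $z_0$, with $Q'(z_0)>0$. Then
$$\sigma=|t|^{\kappa-1}\Sigma(z),\qquad z=x/|t|^\kappa,\qquad \varsigma=\sigma/\mathsf a$$
defines a solution of (1.2) for $t<0$.

**Theorem 1.** *Assume (1.1) and*
$$\mathsf a\neq0,\qquad \mathsf g/\mathsf a<1,\qquad|\mathsf b/\mathsf a|<\varepsilon_0,\tag{1.4}$$
*where $\varepsilon_0>0$ is small, locally uniformly in $\beta$ and $\mathsf g/\mathsf a$. Given $k$ and $\epsilon>0$, there is an entropy solution of the Euler equations on some interval $-T\le t\le0$, consisting of two states $U^\pm$ separated by a Lax shock $x_2=\psi(t,x)$, with the following properties.*

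1. *The functions $\psi$ and $U^\pm-\bar U^\pm$ have compact support. At $t=-T$ they are $C^\infty$, and $\psi_x$ and $U^\pm-\bar U^\pm$ have $C^k$ norm less than $\epsilon$.*
2. *The functions $\psi$ and $U^+$ are $C^\infty$ up to the front and up to $t=0$, except at the space-time origin. The state $U^-$ is $C^\infty$ without exception, and equals $\bar U^-$ to infinite order at $t=0$.*
3. *There are a profile and a number $N_0>\kappa-1>\alpha$ such that, as $L=|x|+|t|^\kappa\to0$,*
$$\psi_x=\varsigma+O(L^{N_0}),\qquad \psi_{xx}=\varsigma_x+O(L^{N_0-1}).$$
*In particular $|t|\,\|\psi_{xx}(t)\|_\infty\to\|\Sigma'\|_\infty/|\mathsf a|>0$.*
4. *The acoustic wave $w_4$ that travels toward the front (see §2.2) has a time-integrable gradient: $\|\nabla w_4(t)\|_\infty=O(|t|^{N_0-\kappa})$.*
5. *As $x\to0^\pm$, $\psi_x(0,x)\sim\mp C_\pm|x|^\alpha/\mathsf a$ with $C_\pm>0$. The exponent $\alpha$ tends to $1/3$ as $\mathsf b/\mathsf a\to0$.*

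Items 2 and 4 express that the singularity is spontaneous: no breaking wave runs into the front from either side.

**Proposition 2.** *Conditions (1.1) and (1.4) hold on a nonempty open set of pairs (Bethe–Weyl equation of state, shock), in the $C^3$ topology. Every weakly stable shock can be made to satisfy (1.4), with either sign of $\mathsf a$, by changing $H$ in an arbitrarily small neighbourhood of the downstream state.*

Theorem 1 follows at once from the next two results.

**Theorem 3.** *For $|\varepsilon|$ small, locally uniformly in $\beta$, there is a profile with $\Sigma\sim\mp C_\pm|z|^\alpha$ at $\pm\infty$, where $C_\pm>0$. As $\varepsilon\to0$ we have $\kappa\to3/2$ and $-1-o(1)\le\Sigma'\le o(1)$.*

**Theorem 4.** *Assume (1.1) and $\mathsf a\ne0$, with no restriction on $\mathsf b$. Every profile satisfying*
$$\inf_z\big(1+(\mathsf g/\mathsf a)\Sigma'(z)\big)>0\tag{1.5}$$
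*is realized, up to a rescaling $\Sigma\mapsto\lambda^{-1}\Sigma(\lambda\,\cdot)$, by an Euler solution with properties 1–4.*

Condition (1.5) says that the emitted sound does not break before the front does.

These results establish the breakdown stage of the Majda–Rosales scenario. I do not prove that the blow-up is stable, and I do not continue the solution past $t=0$ as a Mach stem.

### Method

We first solve the equations to infinite order at the singular point. In one zone the linearized problem reduces to the linearization of (1.2) (§5). In the complementary zone it reduces to the constant-coefficient shock problem (§6).

We then remove the error by solving backward in time with the front held fixed (§8). Backward in time, the Rankine–Hugoniot conditions can be read as boundary data for the *upstream* flow. This step therefore uses only strictly dissipative problems, and weak stability causes no loss of derivatives.

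Several tools are borrowed: characteristic coordinates for blow-up [A, Ch], the self-similar Burgers profile [BSV], perturbation of an explicit profile together with its exponent [EJ], and backward construction from an approximate blow-up solution [Me].

## 2. The equations

### 2.1. The Lopatinskii determinant

With upstream state $\bar U^-$, the Rankine–Hugoniot conditions determine the downstream trace as a smooth function $\mathcal U(\psi_x,\psi_t)$. Put $\mathsf k=2-\mathsf M^2\nu\Gamma$, which is positive by (1.1). The linearization of $\mathcal U$ is (see [CW2, §3])
$$\dot u_1=\nu v\psi_x,\qquad(\dot p,\dot u_2,\dot s)=(p',v',s')(\psi_t+V\psi_x),$$
$$p'=-\frac{\varrho v\nu\mathsf k}{(1+\nu)(1-\mathsf M^2)},\qquad v'=\frac{\nu(\mathsf k-1+\mathsf M^2)}{(1+\nu)(1-\mathsf M^2)},\qquad s'=-\frac{\nu^2v^2}{H_sv_0}.$$
For modes $e^{\lambda t+kx}$, put
$$\hat\lambda=\lambda+Vk,\qquad d=\sqrt{c^2-v^2},\qquad R=(\hat\lambda-dk)^{1/2}(\hat\lambda+dk)^{1/2}.$$
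When $\operatorname{Re}\lambda>0$ and $k\in i\mathbb R$, the three downstream modes that decay in $x_2$ are annihilated by
$$l=\varrho c\,(vk\,du_1-\hat\lambda\,du_2)+R\,dp .$$
Thus $l$ is the left eigenvector of the fourth mode. Apply $l$ to the linearized trace and use $d^2k^2=\hat\lambda^2-R^2$. The resulting symbol $\Delta(\lambda,k)$ is a nonzero constant times
$$\mathsf M^2(1+\nu)R^2+\mathsf{Mk}\,R\hat\lambda+\big(1-\mathsf M^2\nu(1+\Gamma)\big)\hat\lambda^2 .$$
By (1.1), this form is negative at $(R,\hat\lambda)=(0,1)$ and positive at $(1,1)$. Hence
$$\Delta=C(R-r_1\hat\lambda)(R+r_2\hat\lambda),\qquad 0<r_1<1,\quad r_2>0 .$$
Take $V=d/\sqrt{1-r_1^2}>d$, which is the velocity of [CW2]. Then
$$\Delta=C'\,\lambda\,(\lambda+2Vk)\,\frac{R+r_2\hat\lambda}{R+r_1\hat\lambda},\qquad C'\ne0 .\tag{2.1}$$

### 2.2. Characteristic form

Since $V>d$, the downstream flow is supersonic. Let $q$ and $\theta$ be the modulus and argument of $\mathbf u$. Put
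$$\theta_*=\arcsin(c/q),\qquad \mathcal B=H+q^2/2,\qquad \Lambda(p,s,\mathcal B)=\frac{\sqrt{q^2-c^2}}{\varrho cq^2}.$$
Bars denote values at $\bar U^+$; note that $0<\bar\theta<\bar\theta_*$. Use the state variables
$$w_1=\tfrac12\big(p-\bar p+(\theta-\bar\theta)/\bar\Lambda\big),\quad w_2=s-\bar s,\quad w_3=\mathcal B-\bar{\mathcal B},\quad w_4=\theta-\bar\theta-\int_{\bar p}^p\Lambda(\cdot,\bar s,\bar{\mathcal B}).$$
Use the linear spatial coordinates $Y_i=x_1+\omega_ix_2$, where $\omega_1=-\cot(\bar\theta+\bar\theta_*)$ and $\omega_2=-\cot\bar\theta$.

We parametrize the downstream region by a map $X(t,\xi,\eta)$, $\xi\ge\eta$, with components $Y_1=\xi+y_1$ and $Y_2=\eta+y_2$. On the boundary $\xi=\eta=x$ we require $X=(x,\psi)$, that is, $y_i=\omega_i\psi$.

Let $\partial_t$ be taken at fixed $(\xi,\eta)$, and put $\mathbf v=\mathbf u-X_t$. Let $\mathbf e_\pm$ be the two Mach directions of $\mathbf v$, with unit normals $\mathbf n_\pm$ chosen so that $\mathbf v+c\mathbf n_\pm=(|\mathbf v|^2-c^2)^{1/2}\mathbf e_\pm$. Put $\mathsf D=\partial_t+\mathbf v\cdot\nabla$ and $\mathsf D_\pm=\mathsf D+c\,\mathbf n_\pm\cdot\nabla$. The Euler equations are equivalent to
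$$\mathsf D_\pm p+\varrho c\,\mathbf n_\pm\cdot\mathsf D_\pm\mathbf u+\varrho c^2\,\mathbf e_\pm\cdot(\mathbf e_\pm\cdot\nabla)\mathbf u=0,\qquad \mathsf Ds=0,\qquad \mathsf DH+\mathbf v\cdot\mathsf D\mathbf u=\tau p_t .\tag{2.2}$$
The spatial part of the first pair is a multiple of $d\theta\pm\Lambda\,dp$ applied to $\mathbf e_\pm\cdot\nabla U$, with coefficients computed from $\mathbf v$.

We impose the eikonal equations $X_\eta\parallel\mathbf e_+$ and $X_\xi\parallel\mathbf v$. They have the form
$$\partial_\eta Y_1=\lambda_1\partial_\eta Y_2,\qquad\partial_\xi Y_2=\lambda_2\partial_\xi Y_1 .\tag{2.3}$$
Then (2.2) becomes
$$\begin{aligned}&-l_1\cdot w_\eta+\partial_\eta Y_2\;n_1\cdot w_t=0,\qquad l_i\cdot w_\xi+\partial_\xi Y_1\;n_i\cdot w_t=0\quad(i=2,3),\\ &l_4\cdot(\partial_\xi Y_1\,w_\eta+\hat\beta\,\partial_\eta Y_2\,w_\xi)+\partial_\xi Y_1\,\partial_\eta Y_2\;n_4\cdot w_t=0 .\end{aligned}\tag{2.4}$$
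Here $\lambda_i,l_i,n_i,\hat\beta$ are smooth functions of $(w,X_t)$. At $(0,0)$ we have $\lambda_i=0$, $l_i=dw_i$ and
$$\hat\beta=\beta:=1-\frac{\sin(\bar\theta_*-\bar\theta)}{\sin(\bar\theta_*+\bar\theta)}\in(0,1).$$
With $\Lambda_s=\partial_s\Lambda(\bar p,\bar s,\bar{\mathcal B})$, the definition of $w$ gives more precisely
$$l_3=dw_3+O(|X_t|),\qquad l_4=dw_4-\Lambda_sw_2\,dw_1+O(|w|)\,dw_4+O(|w|^2+|w_3|+|X_t|).\tag{2.5}$$

Let $B$ be the matrix with rows $n_i(0,0)$. Define
$$D_1=-\partial_\eta,\quad D_2=D_3=\partial_\xi,\quad D_4=\beta\partial_\xi+\partial_\eta,\qquad\phi=\xi-\beta\eta,$$
$$(\mathcal Aw)_i=D_iw_i+(Bw_t)_i,\qquad \gamma_i=B_{ii},\qquad T_i=D_i+\gamma_i\partial_t .$$
By (2.2), $\gamma_i>0$ and $B_{23}=B_{32}=0$. The operators $T_1,T_2$ are constant multiples of the background operators $\mathsf D_+,\mathsf D$.

The eikonal equations say that $\mathbf v\cdot\mathbf n+c=0$ on the curves $\xi=\text{const}$ and $\mathbf v\cdot\mathbf n=0$ on the curves $\eta=\text{const}$, where $\mathbf n$ is the unit normal. Their linearizations are therefore $T_iy_i=\sum_jg_{ij}w_j$, with constant coefficients satisfying
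$$g_{22}=0,\qquad g_{11}=-\gamma_1\,\frac{1+\varrho c\,\partial_pc}{\varrho c\,\sin(\bar\theta+\bar\theta_*)} .$$

Finally, write the linear part of $\mathcal U$ in the variables $w$ as $a\psi_x+b\psi_t$. Then $a_4=0$, because $\Delta(0,k)=0$ and $l$ is proportional to $dw_4$ at $\lambda=0$. Also $a_1=Vp'\ne0$ and $a_2=Vs'\ne0$. Bernoulli's law for steady shocks gives $\mathcal U_3(\psi_x,0)=0$. Define $c_1$ by $\mathcal U_4(\psi_x,0)=c_1\psi_x^2+O(\psi_x^3)$.

The full problem for $\mathsf u=(w,y,\psi)$ can now be written $\Phi(\mathsf u):=\mathcal P(\mathsf u)+\mathcal R(\mathsf u)=0$. The principal part $\mathcal P$ has components
$$\mathcal Aw-\Lambda_s\,w_2\,(D_4w_1)\,e_4,\tag{P1}$$
$$w|_{\xi=\eta}-a\psi_x-b\psi_t-c_1\psi_x^2\,e_4,\tag{P2}$$
$$T_iy_i-\textstyle\sum_jg_{ij}w_j,\qquad y_i|_{\xi=\eta}-\omega_i\psi\qquad(i=1,2),\tag{P3}$$
where $e_4$ is the fourth basis vector. The remainder $\mathcal R$ is estimated in §7.1.

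### 2.3. The constants

Put $c_0=b_4+B_{41}a_1/\beta+B_{42}a_2$ and $c_2=\Lambda_sa_1a_2$. First-order perturbation of the left eigenvector $l$ at $(\lambda,k)=(0,1)$ gives
$$\frac{l}{l\cdot e_4}=dw_4+\lambda\Big(\frac{B_{41}}{\beta}dw_1+B_{42}\,dw_2+B_{43}\,dw_3\Big)+O(\lambda^2).$$
Hence $\Delta/(l\cdot e_4)=c_0\lambda+O(\lambda^2)$. By (2.1), $c_0\ne0$. We define
$$\mathsf a=\frac{2c_1-c_2}{c_0},\qquad\mathsf b=\frac{(1-\beta)c_2}{c_0},\qquad\mathsf g=\frac{g_{11}a_1}{\gamma_1}.$$

**Proof of Proposition 2.** Weakly stable shocks exist. Take the internal energy $e^s\tau^{-\Gamma}-2\sqrt\tau$, which is Bethe–Weyl for every constant $\Gamma>0$, and take $\tau_0=9$, $\tau=1$. At $\Gamma=0$ the Hugoniot relation is $e^s-e^{s_0}=4/3$. The squared Mach numbers are then $9/2$ upstream and $1/6$ downstream, and $\mathsf M^2\nu=4/3$. So (1.1) holds for small $\Gamma>0$.

Now take any weakly stable shock. Add to $H$ the term $Kf_1(p)\,\epsilon^2f_2((s-\bar s)/\epsilon)$. Here $f_1,f_2$ have small compact supports, $f_1=p-\bar p$ near $\bar p$, and $f_2(y)=y^2/2$ near $0$. For fixed $K$ and small $\epsilon$ the Bethe–Weyl inequalities persist, since they involve at most one $s$-derivative. The shock, the function $w_4(p,\theta)$ and the constants $a,c_0,c_2,\beta,\mathsf g$ are unchanged.

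The Hugoniot relation $H-H_0=\frac12(p-p_0)(\tau+\tau_0)$ shows that, at given $p$, the volume $\tau$ changes by $K(s-\bar s)^2/\mathsf k+O(|p-\bar p|^3)$. The deflection across a steady shock satisfies
$$\tan(\theta_0-\theta)=\frac{p-p_0}{\varrho_0q_0^2-(p-p_0)}\Big(\frac{q_0^2(\tau_0-\tau)}{\tau_0^2(p-p_0)}-1\Big)^{1/2},$$
and the right side has nonzero $\tau$-derivative. Since $a_1,a_2\neq0$, the constant $c_1$ changes by a nonzero multiple of $K$. So $\mathsf a$ can be made arbitrarily large, of either sign, while $\mathsf b,\mathsf g,\beta$ stay fixed. This gives (1.4). All the constants depend continuously on the shock and on the 3-jet of $H$, which gives openness. ∎

## 3. Profiles: proof of Theorem 3

Let $\gamma=2/5$. Let $\mathcal E_k$ be the Banach space of $f\in W^{k,\infty}_{\rm loc}(\mathbb R)$ with $\langle z\rangle^{j-\gamma}f^{(j)}$ bounded for $j\le k$. We have
$$|\mathcal N(f,g)|\lesssim\langle z\rangle^{2\gamma-1}\|f\|_{\mathcal E_1}\|g\|_{\mathcal E_1},\qquad|\mathcal N(f,g)|+|\mathcal N(g,f)|\lesssim\langle z\rangle^{\gamma}\|f\|_{\mathcal E_0}\|g\|_{\mathcal E_2}.\tag{3.1}$$
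The first bound is direct and holds for any $\gamma\in(0,1/2)$. The second follows by one integration by parts. Also
$$\partial_z\mathcal N(f,g)=\mathcal N(f',g)+\mathcal N(f,g'),\qquad(z\partial_z+1)\mathcal N(f,g)=\mathcal N(zf',g)+\mathcal N(f,zg').\tag{3.2}$$
Hence $\mathcal N:\mathcal E_k\times\mathcal E_k\to\mathcal E_k$ is bounded for $k\ge2$, locally uniformly in $\beta$.

**Existence.** Consider
$$\Psi(f,\kappa,\varepsilon)=(\kappa z+f)f'-(\kappa-1)f+\varepsilon\big(\mathcal N(f,f)-\mathcal N(f,f)(0)\big).$$
It is a smooth map from $\{f:\ f,\,zf'\in\mathcal E_4,\ f(0)=0\}\times\mathbb R^2$ to $\{g\in\mathcal E_4:\ g(0)=0\}$. It vanishes at $(-u,3/2,0)$, where $u(z)$ solves $u+u^3=z$.

Write the variation of $f$ as $h(u)/(1+3u^2)$. The linearized equation with right side $g$ becomes
$$uh_u-3h+4\dot\kappa u^3=G:=2(1+3u^2)g .$$
Write $G=G_1u+G_2u^2+G_3u^3+\tilde G$, so that $|\partial_u^j\tilde G|\lesssim\min(|u|^{4-j},|u|^{16/5-j})$ for $j\le4$. Then
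$$\dot\kappa=G_3/4,\qquad h=-\tfrac12G_1u-G_2u^2+\int_0^1\tilde G(\lambda u)\lambda^{-4}\,d\lambda$$
is a bounded right inverse. The implicit function theorem gives a zero $(f,\kappa)$ of $\Psi$ within $O(\varepsilon)$ of $(-u,3/2)$. In particular $\kappa+f'\ge1/4$.

**Smoothness.** Suppose $f\in\mathcal E_k$ with $k\ge4$. Away from $z=0$, solving $\Psi=0$ for $f'$ gives the $\mathcal E_{k+1}$ bounds. Near $z=0$ we use the identity
$$\mathcal N(f,f)''=(1+\beta^{-1})f'f''+(2-\beta-\beta^{-1})\,\mathcal N(f',f'),$$
which follows by integration by parts. It shows that $F=f^{(k)}$ satisfies $(\kappa z+f)F'+A_kF=G_k$ for $z\ne0$, where $G_k$ is Lipschitz and
$$A_k=k(\kappa+f')+1-\kappa+\big(1+\varepsilon(1+\beta^{-1})\big)f' .$$
We have $A_k(0)\ge A_4(0)=\frac12+O(\varepsilon)>0$. A Lipschitz integrating factor reduces the equation to $zF'+AF=G$, with constant $A>0$ and Lipschitz $G$. Its only bounded solution is $\int_0^1\lambda^{A-1}G(\lambda z)\,d\lambda$, which is Lipschitz. So $f\in\mathcal E_k$ for all $k$.

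**Growth.** By (3.1) and (3.2), $\kappa zf'-(\kappa-1)f$ is now a symbol of order $0$. Hence $f=\mp C_\pm|z|^\alpha$ plus a symbol of order $0$. The derivative of $|z|^{-\alpha}f$ is $O(|z|^{-1-\alpha})$ uniformly in $\varepsilon$, so $C_\pm\to1$ as $\varepsilon\to0$.

Finally, set $z_0=-\varepsilon\mathcal N(f,f)(0)/(\kappa(\kappa-1))$ and $\Sigma(z)=f(z-z_0)-\kappa z_0$. This is the required profile. ∎

The rest of the paper proves Theorem 4. Fix a profile satisfying (1.5).

## 4. Weighted classes

In §§4–7, functions are germs at the origin of $\{t\le0,\ \xi\ge\eta\}$, smooth away from the origin. Write $\xi_-=\max(-\xi,0)$ and $\phi_+=\max(\phi,0)$. Define
$$r=|t|+|\xi|+|\eta|,\qquad L=|t|^\kappa+|\xi|+|\eta|,\qquad\vartheta=r+\xi_-^{1/\kappa},\qquad\mu=L/\vartheta,$$
$$\ell_\xi=|\xi|+r^\kappa,\qquad\ell_\eta=|\eta|+r^\kappa,\qquad m=\min(\ell_\xi,\ell_\eta),\qquad(d_1,d_2,d_3,d_4)=(\ell_\eta,\ell_\xi,\ell_\xi,m).$$
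These weights describe an acoustic layer at $\xi=0$ and an entropy layer at $\eta=0$, each of thickness $r^\kappa$. The local time scale is $\vartheta$.

For a weight $W$, write $f\in S(W)$ if for all $i,j,k$ and all $\epsilon>0$
$$|\partial_t^i\partial_\xi^j\partial_\eta^kf|\le C\,W\,\vartheta^{-i-\epsilon}\,\ell_\xi^{-j}\,\ell_\eta^{-k}.$$
For functions on the boundary, each $\partial_x=\partial_\xi+\partial_\eta$ costs $L^{-1}$. Weights multiply under products. The factor $\vartheta^{-\epsilon}$ absorbs logarithms.

The *model class* $\tilde S(W)$ is defined on $t<0$ in the same way, with $r$ replaced by $|t|$ in every weight. In both settings
$$\ell_\xi\ell_\eta\approx mL,\qquad\vartheta^\kappa\lesssim m\lesssim L,\qquad L^\alpha\lesssim\mu,\qquad L\approx\phi_++\xi_-+|t|^\kappa .\tag{4.1}$$
The last relation follows from $\phi=(1-\beta)\xi+\beta(\xi-\eta)$. For the true weights we also have $\mu\lesssim1$.

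Call $W$ *admissible* if $W=L^a\vartheta^{-b}r^{-c}$ with exponents $a,b,c\ge0$. *Data of weight $W$* are sources $F_i\in S(W/d_i)$ and boundary values $G_i\in S(W)$.

**Lemma 5.** *Consider equations $D_iw_i+(B'w_t)_i=F_i$, for $i$ in a subset of $\{1,2,3,4\}$, with $w_i=G_i$ on the boundary for $i\le3$. Here $B'$ is constant, and $B'=0$ in the model setting. Suppose the problem is uniquely solvable among functions with a given support condition, which implies $\phi\approx L$ if $i=4$ occurs. Suppose that for every admissible $W$, data of weight $W$ give $|w|\lesssim W\vartheta^{-\epsilon}$ for all $\epsilon>0$. Then such data give $w\in S(W)$, or $w\in\tilde S(W)$ in the model setting.*

*Proof.* Let $Z=t\partial_t+\xi\partial_\xi+\eta\partial_\eta$. The functions $w_t$, $Zw$ and $\partial_xw$ solve the same problem with data of weights $W/\vartheta$, $W$ and $Wr^{-\kappa}$. Assume the estimates hold for derivatives of order at most $n$, for every admissible weight. They then hold for these three functions. By the equation they also hold for $D_iw_i$, with weight $W/d_i$.

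For $i=1$ it remains to estimate $\partial_\xi w_1$. Use $\partial_\xi=\xi^{-1}(Z-t\partial_t-\eta\partial_\eta)$ where $|\xi|\ge r^\kappa$, and $\partial_\xi=\partial_x-\partial_\eta$ elsewhere. The cases $i=2,3$ are symmetric. For $i=4$ use (4.1) and
$$\phi\,\partial_\xi=Z-t\partial_t-\eta D_4,\qquad\phi\,\partial_\eta=\xi D_4-\beta(Z-t\partial_t).$$
This gives the estimates of order $n+1$. ∎

**Lemma 6.** *Let $i\le3$ and let $W$ be admissible. For data of weight $W$, the solution of $T_if=F$, $f|_{\xi=\eta}=G$ lies in $S(W)$. The same holds for $D_i$ in the model class.*

*Proof.* Follow the characteristic back to the boundary, marking values along it by primes. Then $L'\lesssim L$, $r'\approx r$ and $\xi'\le\xi$. Hence $\vartheta'\gtrsim\vartheta$ and $W'\lesssim W$. By (4.1), the integral of $1/d_i'$ is $O(|\log\vartheta|)$. Apply Lemma 5. ∎

**Lemma 7.** *Let $W=L^a\vartheta^{-b}$ be admissible with $n=a-b/\kappa>0$. Let $F\in\tilde S(W/m)$ be cut off to small $L$. There is a polynomial $P$ such that*
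$$h=\int_0^\infty F(t,\xi-\beta y,\eta-y)\,dy-P(t,\phi)\in\tilde S(W).$$
*It satisfies $D_4h=F$. Changing the cutoff changes $h$ by a function that is smooth at the origin.*

*Proof.* Split $F$ into a part supported in $\phi\ge\epsilon_1L$ and a part supported in $\phi\le2\epsilon_1L$, with $\epsilon_1$ small. For the first part, the integral is supported where $\phi\approx L$, and the proof of Lemma 6 applies.

On the support of the second part, $\vartheta^\kappa\approx m\approx L$ by (4.1). Decompose this part into pieces supported where $L\approx2^{-j}$. The corresponding integrals $h_j$ are smooth, including at the origin, and are supported in $L\lesssim2^{-j}$. They satisfy
$$|\partial_t^i\partial_{\xi,\eta}^kh_j|\lesssim2^{-j(n-\epsilon-i/\kappa-k)} .$$
Near the origin $h_j$ depends only on $(t,\phi)$. Give $t$ the degree $1/\kappa$, and let $P_j$ be the Taylor polynomial of $h_j$ of weighted degree less than $n$. The series $\sum P_j$ converges.

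To sum $h_j-P_j$, use Taylor's remainder estimate when $2^{-j}\gg L$, and bound the two terms separately otherwise. The geometric series give the bounds $L^{n-\epsilon-i/\kappa-k}$. So the sum lies in $\tilde S(L^n)\subset\tilde S(W)$. A change of cutoff affects only finitely many $h_j$. ∎

We will also use the following consequence of Taylor's formula.

**(E)** If $\Pi(t,x)$ is smooth at the origin and is $O(L^{n-\epsilon})$ on $x\le0$ for every $\epsilon>0$, then $\Pi(t,\phi/(1-\beta))\in\tilde S(L^n)$. This function is annihilated by $D_4$ and has trace $\Pi$.

### The model solution

By homogeneity and (1.3), $\sigma\in\tilde S(L^\alpha)$ on $x\ge0$. On any region $z\le z_1$ we have $L(t,x-y)\approx L(t,x)+y$ for $y\ge0$. Induction on $i$, using (1.2), then gives
$$|\partial_t^i\partial_x^j\sigma|\lesssim L^{\alpha-j-i/\kappa}\qquad(z\le z_1).\tag{4.2}$$
So $\sigma\in\tilde S(L^\alpha)$. From (1.2), (3.1) and (3.2) we also get $|\partial_x^j\sigma_t|\lesssim L^{2\alpha-1-j}$ everywhere.

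In the model setting we write $f(\xi)$ for $f(t,\xi)$. Put $\tilde w_1=a_1\varsigma(\xi)$ and $\tilde w_2=a_2\varsigma(\eta)$. Lemma 7 gives $I\in\tilde S(L^{2\alpha})$ with
$$D_4I=\Lambda_s\tilde w_2D_4\tilde w_1=c_2\beta\,\varsigma(\eta)\varsigma_x(\xi).$$
Differentiate the integral for $I$ and integrate by parts. Modulo a function smooth at the origin, the trace of $I$ satisfies
$$\partial_xI=c_2\big(\varsigma\varsigma_x-(1-\beta)\mathcal N(\varsigma,\varsigma)\big)=c_0\varsigma_t+2c_1\varsigma\varsigma_x .$$
The second equality is (1.2). Since $2\alpha<1$, (E) lets us adjust $I$ so that the identity is exact. Then $\varsigma\,dx+c_0^{-1}(I-c_1\varsigma^2)\,dt$ is closed. Its primitive $\psi^*$ vanishing at the origin satisfies
$$\psi^*\in\tilde S(L^{1+\alpha}),\qquad\psi^*_t\in\tilde S(L^{2\alpha}),\qquad\psi^*_x=\varsigma,\qquad c_0\psi_t^*+c_1\varsigma^2=I|_{\xi=\eta}.\tag{4.3}$$

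### Spaces of unknowns and residuals

Put $W_1=W_2=L^N$ and $W_3=W_4=\mu L^N$.

- $\mathcal X^N$ consists of the $(w,y,\psi)$ with $w_i\in S(W_i)$ and $y_i,\psi\in S(L^{N+1})$.
- $\mathcal Y^N$ consists of the residuals whose components lie in $S(W_i/d_i)$ for (P1), in $S(W_i)$ for (P2), and in $S(L^{N+1}/d_i)$ and $S(L^{N+1})$ for (P3).

In §§5–6 we omit $y$ and (P3). Tildes denote the model versions of these spaces.

## 5. The linearized Majda–Rosales problem

For real constants $k_0,k_1,k_2$, let $\mathcal M=\mathcal M_0+K$, where
$$\mathcal M_0\chi=\chi_t+\sigma\chi_x+k_0\sigma_x\chi,$$
$$K\chi=\int_0^\infty\big[k_1\sigma_{xx}(x-y)\chi(x-\beta y)+k_2\sigma_{xx}(x-\beta y)\chi(x-y)\big]dy .$$

**Lemma 8.** *Let $1<M'<M_1$ and $g\in\tilde S(L^{M_1}/\vartheta)$. There is $\chi\in\tilde S(L^{M'})$, vanishing for large $L$, such that $\mathcal M\chi-g$ is smooth at the origin.*

*Proof.* Cut $g$ off to small $L$. Fix $z_1>|z_0|$ and let $\Omega=\{t\le0,\ x\le2z_1|t|^\kappa\}\setminus\{0\}$. Let $C^k_M$ be the space of $C^k$ functions on all of $\Omega$ with norm
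$$\sum_{i+j\le k}\sup L^{-M+i/\kappa+j}|\partial_t^i\partial_x^jf|.$$
Below, $M$ ranges over a small closed subinterval of $(M',M_1)$ that avoids a discrete exceptional set. We put $n=M-1/\kappa$, and $k$ is any sufficiently large integer.

*Step 1: for $G\in C^k_n$, the equation $\mathcal M_0f=G$ has a unique solution in $C^k_M$.*

Put $s=-\log|t|\in\mathbb R$ and $f=|t|^{\kappa M}F(s,z)$. The equation becomes
$$F_s+QF_z+(k_0\Sigma'-\kappa M)F=|t|^{-\kappa n}G .$$
The flow of $Q$ leaves a small interval around $z_0$ at both ends. So the left side defines a semigroup on the $C^k$ functions on that interval. Put $\nu_j=jQ'(z_0)+k_0\Sigma'(z_0)-\kappa M$, and exclude those $M$ for which some $\nu_j$ vanishes.

The subspace of functions with zero $(k-1)$-jet at $z_0$ is invariant. On it the semigroup decays exponentially in the norm $\sup|\partial_z^kF|$, provided $\nu_k>0$ and the interval is small. This follows by differentiating the equation $k$ times. On the quotient, the generator is triangular with eigenvalues $-\nu_j\ne0$, $j<k$.

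There is therefore a unique solution bounded for $s\in\mathbb R$. Its $s$-derivatives are estimated from the equation. Extend it to $\Omega$ along the characteristics $\dot x=\sigma$. By (4.2) these are smooth up to $t=0$. Along them $L$ changes by a bounded factor, because $d\log|x|/ds=\Sigma/z$ decays exponentially as $z\to-\infty$. This proves Step 1.

*Step 2: the nonlocal term is smoothing.*

Write $K\chi=\int_{-\infty}^x\mathfrak k(t,x,y)\chi(t,y)\,dy$. By (4.2), for $(t,x)\in\Omega$ and $y\le x$,
$$|\partial_t^i\partial_{x,y}^j\mathfrak k|\lesssim L(t,y)^{\alpha-2-j-i/\kappa}.$$
Exclude $n\in\mathbb N+\mathbb N/\kappa$. Let $\mathsf T$ take the Taylor polynomial in $(t,x)$ at $(0,0)$, of weighted degree less than $n$, at fixed $y<0$. Define
$$K^{\rm r}\chi=\int_{-\infty}^x\mathfrak k\chi\,dy-\int_{-\infty}^0\mathsf T(\mathfrak k\chi)\,dy,$$
where the two integrands are combined near $y=-\infty$. Each Taylor term is integrable at $y=0$, and the Taylor remainder is integrable at $-\infty$.

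The operator $K^{\rm r}$ is homogeneous under $(t,x)\mapsto(\rho^{1/\kappa}t,\rho x)$. An $x$-derivative either falls on $\mathfrak k$ or produces a boundary term. Estimating at $L\approx1$ and rescaling, we find that
$$K^{\rm r}:C_M^k\to C^k_n,\qquad\partial_xK^{\rm r}:C^k_M\to C^k_{n-1}$$
are bounded.

Let $\mathcal T=\mathcal M_0^{-1}K^{\rm r}$ and $f=\mathcal T\chi$. Then
$$(\mathcal M_0+\sigma_x)f_x=\partial_xK^{\rm r}\chi-k_0\sigma_{xx}f\in C^k_{n-1}.$$
Existence and uniqueness in Step 1, with $k_0+1$ and $M-1$, give $f_x\in C^k_{M-1}$. The equation then gives $f_t\in C_n^k$. Thus $\mathcal T:C^k_M\to C_M^{k+1}$ is bounded.

*Step 3: solution on $\Omega$.*

Restrict $\mathcal T$ to functions homogeneous of complex degree $\lambda$, with $\operatorname{Re}\lambda=M$. Identify these with functions on a compact arc transverse to the scaling. We obtain a family $\mathcal T(\lambda)$. It is holomorphic, because $\mathcal M_0$ depends on $\lambda$ only through a bounded multiplier and $K^{\rm r}$ is an explicit integral.

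By Step 2, $\mathcal T(\lambda)$ is compact. Homogeneous functions satisfy $|\lambda|\,\|f\|_{C^k_M}\lesssim\|f\|_{C_M^{k+1}}$, so $\mathcal T(\lambda)$ has norm $O(1/|\lambda|)$ in $C^k_M$. By the analytic Fredholm theorem, we can choose $M$ so that $(1+\mathcal T(\lambda))^{-1}$ exists and is uniformly bounded on the line $\operatorname{Re}\lambda=M$.

Since $M<M_1$, the Mellin transform writes $g|_\Omega$ as an absolutely convergent integral, in $C^k_n$, of homogeneous functions. Solving for each of them gives $\chi_1\in C_M^k$ with $(\mathcal M_0+K^{\rm r})\chi_1=g$. The identity $\chi_1=\mathcal M_0^{-1}g-\mathcal T\chi_1$ shows that $\chi_1\in C^k_M$ for every $k$.

Now cut $\chi_1$ off at $L\approx1$, and also between $z=z_1$ and $z=2z_1$. On $z\le z_1$, near the origin, $\mathcal M\chi_1-g$ then agrees with a function $\Pi$ that is smooth at the origin. So $g'=g+\Pi-\mathcal M\chi_1$ is supported in $z\ge z_1$. By Lemma 7 it lies in $\tilde S(L^M/\vartheta)$ up to a smooth function. By (E), that smooth function lies in the same class. Thus $g'\in\tilde S(x^M/|t|)$.

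*Step 4: the region $z\ge z_1$.*

Cut $g'$ off to small $L$. Decrease $M$ slightly, keeping $M>M'$. Then for every $\epsilon>0$, every derivative of $tg'$ by the fields $t\partial_t$ and $x\partial_x$ is $O(x^Mz^\epsilon)$.

We solve $\mathcal M\chi_2=g'$ with $\chi_2=0$ for $z\le z_1$. This is a Volterra equation in $z$. Indeed, $d\log z/ds=Q/z\approx1$ along characteristics, and
$$|t\sigma/x|\lesssim z^{-1/\kappa},\qquad|t\sigma_x|\lesssim1,\qquad|tK\chi_2|\lesssim\|\Sigma''\|_{L^1}\sup_{y\le x}|\chi_2(t,y)| .$$
The same bounds hold for all derivatives of $\sigma$ by $t\partial_t$ and $x\partial_x$. These fields act on the bilinear terms by Leibniz' rule, as in (3.2).

Let $E_k(z)$ be the supremum, up to the level $z$, of $x^{-M}$ times the $k$-th derivatives of $\chi_2$ by these fields. Integration along characteristics gives
$$E_k(z)\le C_kz+\int_{z_1}^z\big[(A_0+C_ky^{-1/\kappa})E_k+C_k\textstyle\sum_{j<k}E_j\big]\dfrac{dy}y,$$
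with $A_0$ independent of $k$. Picard iteration and Gronwall's lemma give a smooth solution with $E_k\lesssim z^A$ for all $k$, where $A=A_0+2$.

To improve the exponent, integrate by parts once in $K$ and use $\int_{|y|\lesssim x}|\sigma_x|\,dy\lesssim x^\alpha$. This gives
$$t\,\partial_t\chi_2=tg'+O(x^Mz^{A-1/\kappa}),$$
together with all derivatives by the two fields. Integrating in $t$ from $z=z_1$ replaces $A$ by $\max(A-1/\kappa,\epsilon)$. After finitely many repetitions, $\chi_2\in\tilde S(L^M)$. Cutting $\chi_2$ off at $L\approx1$ has no effect near the origin. Take $\chi=\chi_1+\chi_2$. ∎

Define the model operator $\tilde{\mathcal L}(h,\chi)$. Its interior components are
$$D_1h_1,\qquad D_2h_2,\qquad D_3h_3+B_{31}\partial_th_1,$$
$$D_4h_4+B_{41}\partial_th_1+B_{42}\partial_th_2-\Lambda_s(\tilde w_2D_4h_1+h_2D_4\tilde w_1).$$
Its boundary components are
$$h_1-a_1\chi_x,\qquad h_2-a_2\chi_x,\qquad h_3-b_3\chi_t,\qquad h_4-b_4\chi_t-2c_1\varsigma\chi_x .$$
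By (4.1) it maps $\tilde{\mathcal X}^N$ to $\tilde{\mathcal Y}^N$.

**Proposition 9.** *If $0<N'<N$ and $f\in\tilde{\mathcal Y}^N$, then $\tilde{\mathcal L}(h,\chi)=f$ has a solution in $\tilde{\mathcal X}^{N'}$.*

*Proof.* First take $\chi=0$ and solve successively for $h_1,h_2,h_3,h_4$ by Lemmas 6 and 7. This leaves only a defect in the fourth boundary condition, of class $\tilde S(L^{N+1}/\vartheta)$.

For $\chi\in\tilde S(L^{N'+1})$, the other seven homogeneous equations are solved by
$$h_1=a_1\chi_x(\xi),\qquad h_2=a_2\chi_x(\eta),\qquad h_3=-B_{31}a_1\chi_t(\xi)+(b_3+B_{31}a_1)\chi_t(\eta),$$
$$h_4=-\frac{B_{41}a_1}\beta\chi_t(\xi)-B_{42}a_2\chi_t(\eta)+c_2\Big[\varsigma(\eta)\chi_x(\xi)-\frac1\beta\varsigma_x(\eta)\chi(\xi)+\beta\chi(\eta)\varsigma_x(\xi)+J\Big].$$
Here $J$ is the solution given by Lemma 7 of
$$D_4J=\beta^{-1}\varsigma_{xx}(\eta)\chi(\xi)-\beta^2\chi(\eta)\varsigma_{xx}(\xi).$$
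By (4.1), $\varsigma_x\in\tilde S(1/\vartheta)$ and $\varsigma_{xx}\in\tilde S(1/(m\vartheta))$, whether evaluated at $\xi$ or at $\eta$. So $(h,\chi)\in\tilde{\mathcal X}^{N'}$.

For suitable $k_0,k_1,k_2$, the fourth boundary component equals $-c_0\mathcal M\chi$ plus a smooth function. Lemma 8 therefore removes the defect up to a smooth function. That function lies in $\tilde S(L^{N'+1}/\vartheta)$, so (E) absorbs it into $h_4$. ∎

## 6. The acoustic zone

Since $1<\kappa<2$, we have $2\alpha>\kappa-1$. Fix $\delta>0$ with
$$3\delta<\alpha,\qquad N_0:=2\alpha-2\delta>\kappa-1 .$$
Define
$$\mathcal F=\{\phi>0,\ |t|+\xi_-^{1/\kappa}\le4\phi^{1-\delta}\}.$$
This set is preserved when $t$, $\xi$ and $\phi$ increase. On $\mathcal F$ we have $L\approx\phi$ and $\mu\gtrsim L^\delta$.

Let $\varpi$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Put
$$\zeta=1-\varpi(t/\phi^{1-\delta})\,\varpi(\xi/\phi^{\kappa(1-\delta)})\quad(\phi>0),\qquad\zeta=1\quad(\phi\le0).$$
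Then $\zeta\in S(1)$, and $1-\zeta$ is supported in $\mathcal F$. On $\operatorname{supp}\zeta$, (4.1) gives $|t|+\xi_-^{1/\kappa}\gtrsim L^{1-\delta}$. Consequently:
$$\text{on }\operatorname{supp}\zeta,\quad \mu\lesssim L^\delta,\quad \xi\le|t|,\quad\text{and the true and model }\vartheta,\ell_\xi,\ell_\eta\text{ are comparable.}\tag{6.1}$$

**Lemma 10.** *For data of admissible weight $W$ supported in $\mathcal F$, the problem*
$$\mathcal Aw=F,\qquad w_i|_{\xi=\eta}=G_i\quad(i\le3)$$
*has a unique solution supported in $\mathcal F$, and $w\in S(W)$. The same holds for each scalar equation $T_iw_i=F_i$.*

*Proof.* The linearized Euler system is symmetrizable. So there is a matrix $\Theta$ such that $\Theta\mathcal A$ is symmetric and $\Theta B>0$. Symmetry forces $\Theta$ to be symmetric and block diagonal, with blocks $\{1\},\{2,3\},\{4\}$. Because the flow is supersonic, the coordinate along the flow is timelike, and every $D_i$ increases it. Hence $\Theta>0$.

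Since $D_i(\xi-\eta)>0$ exactly for $i\le3$, the boundary condition is maximal strictly dissipative. For small $c_*>0$ and large $C_*$, the symbol of $\Theta\mathcal A$ is nonnegative on the differentials of
$$\xi,\qquad\phi,\qquad t-c_*\phi,\qquad C_*(\xi+\phi)-t .$$
By the energy inequality, the solution at a point $P$ depends only on the data in the set $J(P)\subset\overline{\mathcal F}$ where these four functions do not exceed their values at $P$.

Let $\phi_0=\phi(P)$. The set $J(P)$ has diameter $O(\phi_0)$. On it $|t'|+c_*\phi'\ge|t|+c_*\phi_0$, so $r'\approx r$. In particular $J(P)$ avoids the origin. Existence, uniqueness and smoothness now follow from the standard linear theory [BS, Ch. 9].

By Lemma 5 it remains to bound $|w(P)|$. Cut the data off smoothly at a distance from $J(P)$ equal to a small multiple of $\phi_0$. Work in $\mathcal D=\{t'\le t,\ \xi'\le\xi,\ \phi'\le\phi_0\}$, and rescale so that $\phi_0=1$. On $\mathcal D$ all functions are supported in a box of bounded size. On the support of the data, $W'\lesssim W$ and $\vartheta'\gtrsim\vartheta$. Time derivatives of the data cost nothing after rescaling, since $\phi_0\lesssim\vartheta$. Put $W_*=(W\vartheta^{-\epsilon})(P)$.

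Let $w^\circ$ solve $T_iw_i^\circ=F_i$ with the same boundary values. Integration along characteristics gives $|\partial_t^jw^\circ|\lesssim W_*$ on $\mathcal D$. This proves the scalar statement.

Let $B'$ be the off-diagonal part of $B$. Then $\mathcal A(w-w^\circ)=-B'w_t^\circ$, with homogeneous boundary conditions. The energy inequality gives $\|\partial_t^jw\|_{L^2(\mathcal D)}\lesssim W_*$. Integrating twice along characteristics,
$$w_i=w_i^\circ-T_i^{-1}(B'w^\circ_t)_i+\sum_jB'_{ij}\,T_i^{-1}T_j^{-1}(B'w_{tt})_j .$$
If $B'_{ij}\ne0$, then $D_i$ and $D_j$ are transverse, because $B_{23}=B_{32}=0$. So the last term is bounded by
$$C\iint\sup_{t'}|w_{tt}|\,d\xi'd\eta'\lesssim\|\partial_t^3w\|_{L^2(\mathcal D)}\lesssim W_* .\qquad∎$$

**Proposition 11.** *Let $N>0$, and let $(F,G)\in\mathcal Y^N$ be supported in $\mathcal F$. Then*
$$\mathcal Ah=F,\qquad h|_{\xi=\eta}-a\chi_x-b\chi_t=G$$
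*has a solution $(h,\chi)\in\mathcal X^N$ supported in $\mathcal F$.*

*Proof.* Let $\chi\in S(L^{N+1})$ be supported in $\mathcal F$. Lemma 10 solves all the equations except the fourth boundary condition, with $h\in S(L^N)$. Its scalar version, applied to $T_ih_i=F_i-(B'h_t)_i$, improves this to $h_3,h_4\in S(\mu L^N)$; here we use $a_3=0$.

Doing this first with $\chi=0$ reduces us to $F=0$ and $G=ge_4$, with $g\in S(x^{N+1}/r)$. By §2.1, the remaining condition, after Laplace transformation, is
$$\Delta\,\hat\chi=-(l\cdot e_4)\,\hat g .\tag{6.2}$$

Consider $\hat E=-\lambda\,(l\cdot e_4)/(\hat\lambda\Delta)$ on the tube
$$\operatorname{Re}(\lambda+(V-d)k)>0,\qquad\operatorname{Re}(\lambda+2Vk)>0 .$$
There $\operatorname{Re}R>0$ and $\operatorname{Re}\hat\lambda>0$. By (2.1), $\hat E$ is holomorphic, is homogeneous of degree $-1$, and grows at most polynomially toward the edge of the tube. By the Paley–Wiener theorem for tubes [RS, §IX.3], it is the Laplace transform of a distribution $E$ supported in the cone $(V-d)t\le x\le2Vt$.

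This distribution is homogeneous of degree $-1$. Thus $E=x^{-1}E_0(t/x)$, where $E_0$ is a distribution with compact support in $(0,\infty)$. With $f=g_t+Vg_x\in S(x^N/r)$, define $\chi$ by
$$\chi_t=E*f=\int_0^x\big\langle E_0(\rho),f(t-\rho y,x-y)\big\rangle\,dy,\qquad\chi=0\ \text{ outside }\mathcal F .$$
In this integral $r'\approx r$. Each $\rho$-derivative costs $y/r\lesssim1$. Hence $|\chi_t|\lesssim x^{N+1}r^{-1-\epsilon}$. Commuting with $\partial_t$ and $t\partial_t+x\partial_x$ gives $\chi_t\in S(x^{N+1}/r)$. Integrating in $t$ loses only a logarithm, so $\chi\in S(L^{N+1})$.

Finally, $\chi$ and $h$ at a given point depend only on the values of $g$ in a compact set that avoids the origin. To verify the boundary condition there, we may therefore replace $g$ by a function in $C_c^\infty(\mathbb R^2)$. The Laplace transform is then legitimate, and (6.2) holds by construction. ∎

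## 7. A solution to infinite order

### 7.1. The remainder

For $\mathsf u\in\mathcal X^\alpha$ and $\dot{\mathsf u}\in\mathcal X^N$ with $N\ge\alpha$, we claim
$$\mathcal R(\mathsf u)\in\mathcal Y^{2\alpha},\qquad\mathcal R(\mathsf u+\dot{\mathsf u})-\mathcal R(\mathsf u)\in\mathcal Y^{N+\alpha}.\tag{7.1}$$
For $\mathsf u\in\mathcal X^\alpha$ the relevant factors have the following weights.

| Factor | Weight |
|---|---|
| $w,\ \psi_x$ | $L^\alpha$ |
| $w_3,\ w_4,\ X_t,\ \psi_t$, and products $w_iw_j,\ \psi_x^2$ | $\mu L^\alpha$ |
| $w_t$ | $\mu L^{\alpha-1}$ |
| $w_\xi$ and $w_\eta$ | $L^\alpha/\ell_\xi$ and $L^\alpha/\ell_\eta$ |
| $l_4\cdot w_\xi$ and $l_4\cdot w_\eta$ | $\mu L^\alpha/\ell_\xi$ and $\mu L^\alpha/\ell_\eta$ |
| $\partial_\xi y_1$ and $\partial_\eta y_2$ | $L^{1+\alpha}/\ell_\xi$ and $L^{1+\alpha}/\ell_\eta$ |

The first equations of (2.3) and (2.4) contain no $\xi$-derivative. The second equation of (2.3), and the equations $i=2,3$ of (2.4), contain no $\eta$-derivative. So the table gives the required weights for their nonlinear terms. For $i=3$ each such term contains $X_t$ or $w_t$, by (2.5), and this supplies the factor $\mu$.

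In the fourth equation, (2.5) and $\ell_\xi\ell_\eta\approx mL$ show that every term not kept in (P1) has weight $\mu L^{2\alpha}/m$.

The boundary remainders are $O(|\nabla\psi|^2)$ for $i=1,2$, and $O(|\psi_x|^3+|\psi_t||\nabla\psi|)$ for $i=3,4$.

This proves the first claim. Each remainder term is a product of listed factors with a smooth function of $(w,X_t)$ or of $\nabla\psi$. Varying one factor or argument replaces $L^\alpha$ by $L^N$, which proves the second claim.

### 7.2. The leading term

The function $\psi^*$ need not be smooth at $t=0$, $x>0$. We replace it by
$$\psi^0(t,x)=\psi^*\big(t-x\,\varpi(x/|t|-3),\,x\big).$$
This equals $\psi^*$ for $x\le|t|$. For $x\ge|t|$ its time argument has size $\approx x$. By (4.3) and the bounds on $\sigma_t$,
$$\psi^0\in S(L^{1+\alpha}),\qquad\psi_t^0\in S(L^{2\alpha}),\qquad|\partial_x^j(\psi^0_x-\varsigma)|\lesssim L^{2\alpha-j-\epsilon}\quad(j=0,1).\tag{7.2}$$

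Put $t_i=t-\gamma_i(\xi-\eta)$. For a boundary function $f$, write $f^{(1)}=f(t_1,\xi)$ and $f^{(2)}=f(t_2,\eta)$. Then $T_if^{(i)}=0$, so Lemma 6 applies to $f^{(i)}$. Writing $\psi$ for $\psi^0$, define
$$\begin{aligned}w_1^0&=a_1(\psi_x)^{(1)},\qquad w_2^0=a_2(\psi_x)^{(2)},\\ w_3^0&=-B_{31}a_1(\psi_t)^{(1)}+(b_3+B_{31}a_1)(\psi_t)^{(2)},\\ w_4^0&=-\beta^{-1}B_{41}a_1(\psi_t)^{(1)}-B_{42}a_2(\psi_t)^{(2)}+\zeta I,\\ y_1^0&=\mathsf g\,(t-t_1)(\psi_x)^{(1)}+\omega_1\psi^{(1)}+g_{12}a_2(\psi^{(1)}-\psi^{(2)}),\\ y_2^0&=\omega_2\psi^{(2)}+g_{21}a_1(\psi^{(1)}-\psi^{(2)}).\end{aligned}$$
Then $\mathsf u^0=(w^0,y^0,\psi^0)\in\mathcal X^\alpha$, and $w^0_3,w^0_4\in S(L^{2\alpha})$.

For $i=1,2$ we have $D_i(w_i^0-\tilde w_i)=-\gamma_i\partial_tw_i^0$, with zero boundary values on $x\le|t|$. Lemma 6 and (6.1) give
$$w_i^0-\tilde w_i\in S(\mu L^\alpha)\quad\text{on }\operatorname{supp}\zeta .\tag{7.3}$$

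We claim that
$$\Phi(\mathsf u^0)\in\mathcal Y^{2\alpha-\delta}=\mathcal Y^{N_0+\delta}.\tag{7.4}$$
By (7.1) it suffices to check $\mathcal P(\mathsf u^0)$.

- In (P1) with $i=1,2$, we have $T_iw_i^0=0$. What remains is a multiple of $(\psi_{xt})^{(3-i)}\in S(L^{2\alpha}/d_i)$, together with terms in $S(L^{2\alpha}/\vartheta)$.
- In (P1) with $i=3,4$, the terms containing $\psi_{xt}$ cancel. What remains lies in $S(L^{2\alpha}/\vartheta)=S(\mu L^{2\alpha-1})$, apart from $D_4(\zeta I)-\Lambda_sw_2^0D_4w_1^0$.
- By (7.3), that last expression is the sum of a term in $S(\mu L^{2\alpha}/m)$ and a term in $S(L^{2\alpha}/m)$ supported in $\mathcal F$. On $\mathcal F$ we have $L^{2\alpha}\lesssim\mu L^{2\alpha-\delta}$.
- In (P2), the first two components are $-b_i\psi_t\in S(L^{2\alpha})$, and the third vanishes. The fourth is $\zeta I-c_0\psi_t-c_1\psi_x^2\in S(L^{2\alpha})$, which is supported in $\mathcal F$ by (4.3).
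- In (P3), the boundary conditions are exact. The terms containing $\psi_x$ cancel, because $g_{22}=0$ and $g_{11}a_1=\gamma_1\mathsf g$. The rest lies in $S(L^{2\alpha})$.

This proves (7.4).

### 7.3. Iteration

Let $\mathcal L=d\mathcal P(\mathsf u^0)$.

**Lemma 12.** *If $0<N'<N$ and $f\in\mathcal Y^N$, there is $\dot{\mathsf u}\in\mathcal X^{N'}$ with $\mathcal L\dot{\mathsf u}-f\in\mathcal Y^{N'+\delta}$.*

*Proof.* Ignore (P3) at first. By (6.1), $\zeta f\in\tilde{\mathcal Y}^N$. Proposition 9 gives $\tilde{\mathsf u}\in\tilde{\mathcal X}^{N'}$ with $\tilde{\mathcal L}\tilde{\mathsf u}=\zeta f$. By (6.1) again, $\zeta\tilde{\mathsf u}\in\mathcal X^{N'}$.

The difference $\mathcal L-\tilde{\mathcal L}$ consists of the following terms:

- $(Bh_t)_i$ and $b_i\chi_t$ in the components $i=1,2$;
- $\partial_th_3$ and $\partial_th_4$ in the components $i=3,4$;
- terms containing $w_i^0-\tilde w_i$.

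Applied to $\zeta\tilde{\mathsf u}$, each has an extra factor $\mu$ relative to $\mathcal Y^{N'}$. For the last kind this uses (7.3) and $L^\alpha\lesssim\mu$. Since $\mu\lesssim L^\delta$ on $\operatorname{supp}\zeta$, all these terms lie in $\mathcal Y^{N'+\delta}$.

The defect $f-\tilde{\mathcal L}(\zeta\tilde{\mathsf u})$ lies in $\mathcal Y^{N'}$ and is supported in $\mathcal F$. Solve for it by Proposition 11. This neglects the linearized quadratic terms of (P1) and (P2), which have weights $L^{N'+\alpha}/m$ and $L^{N'+\alpha}$. On $\mathcal F$ we have $L^\alpha\lesssim\mu L^{\alpha-\delta}\lesssim\mu L^\delta$, so they too lie in $\mathcal Y^{N'+\delta}$.

Finally, solve the components (P3) exactly by Lemma 6. ∎

Suppose $\mathsf u-\mathsf u^0\in\mathcal X^{N_0}$ and $\dot{\mathsf u}\in\mathcal X^N$ with $N\ge N_0$. Then
$$\Phi(\mathsf u+\dot{\mathsf u})-\Phi(\mathsf u)-\mathcal L\dot{\mathsf u}\in\mathcal Y^{N+\delta}.\tag{7.5}$$
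For $\mathcal R$ this is (7.1). The quadratic terms of $\mathcal P$ contribute an element of $\mathcal Y^{N+N_0-\alpha}$, and $N_0-\alpha>\delta$.

Put $N_j=N_0+j\delta/2$. Starting from (7.4), Lemma 12 and (7.5) give inductively a sequence $\mathsf u^j$ with
$$\mathsf u^{j+1}-\mathsf u^j\in\mathcal X^{N_{j+1}},\qquad\Phi(\mathsf u^j)\in\mathcal Y^{N_j+\delta}.$$
Sum the corrections by Borel's method, cutting off the $j$-th one to $L\lesssim\epsilon_j$ with $\epsilon_j\to0$ fast enough. These cutoffs are uniformly bounded in $S(1)$. We obtain $\mathsf u$ with $\mathsf u-\mathsf u^j\in\mathcal X^{N_{j+1}}$ for all $j$.

Then $\Phi(\mathsf u)\in\mathcal Y^N$ for every $N$. So $\Phi(\mathsf u)$ is *flat*: all its derivatives vanish to infinite order at the origin. After adding flat functions to $w$ and $y$, we may assume that the boundary conditions hold exactly.

### 7.4. Return to physical space

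Since $m\ge r^\kappa$ and $L\lesssim r$, the first derivatives of $y-y^0$ are $O(r^{1+N_0-\kappa})=o(1)$. Hence
$$\frac{\partial(Y_1,Y_2)}{\partial(\xi,\eta)}=\operatorname{diag}\big(1+\mathsf g\,(t-t_1)\,\psi^0_{xx}(t_1,\xi),\ 1\big)+o(1).$$
For $\xi\ge|t_1|$ the first entry is $1+o(1)$. For $\xi\le|t_1|$ it equals
$$1+\frac{\mathsf g}{\mathsf a}\,\frac{t-t_1}{|t_1|}\,\Sigma'(\xi/|t_1|^\kappa),\qquad\text{where }0\le\frac{t-t_1}{|t_1|}\le1 .$$
By (1.5), the Jacobian matrix is bounded and has uniformly positive symmetric part. So $X(t,\cdot)$ is a bi-Lipschitz map of a half-disc onto a one-sided neighbourhood of the front.

Composing with $X^{-1}$ gives a state $U^{\rm a}$ on $x_2\ge\psi$, near the origin and smooth away from it. It satisfies the Rankine–Hugoniot conditions with $\bar U^-$. All derivatives of $U^{\rm a}$ and $\psi$ grow at most like powers of $1/r$. By (2.2)–(2.4), the Euler residual of $U^{\rm a}$ is therefore flat.

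By (7.2), the first derivatives of $w_1^0,w_2^0$ are $O(1/r)$. Those of $w_3^0$, $w_4^0$ and $w-w^0$ are $O(r^{N_0-\kappa})$. Hence
$$|\nabla_{t,x}U^{\rm a}|+|\nabla_{t,x}^2\psi|\lesssim1/r,\qquad|\nabla w_4|\lesssim r^{N_0-\kappa}.\tag{7.6}$$
Property 3 follows from (7.2) and $\psi-\psi^0\in S(L^{1+N_1})$.

## 8. The exact solution

### 8.1. Localization

Use the coordinate $y=x_2-\psi(t,x)$. The Euler equations take the symmetric form
$$A_0U_t+A_1U_x+A_nU_y=0,\qquad A_n=A_2-\psi_xA_1-\psi_tA_0 .\tag{8.1}$$
The matrix $A_n$ is invertible near both background states.

Multiply $\psi$ and $U^{\rm a}-\bar U^+$ by spatial cutoffs at a small radius $r_0$, and restrict to $|t|\le r_0$. Then $\nabla\psi$ and $U^{\rm a}-\bar U^+$ are uniformly small. From now on $\psi$ is fixed. We make two corrections by Borel's lemma, each of which can be taken uniformly small.

First, (8.1) and the trace $\mathcal U(\psi_x,\psi_t)$ determine a formal Taylor series in $y$. Its coefficients differ from those of $U^{\rm a}$ by smooth, compactly supported functions that are flat at the origin. Add a smooth function with these differences as its Taylor coefficients. The jump conditions now hold exactly, and the residual is smooth and flat on $y=0$.

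Second, add a smooth function that vanishes at $t=0$, choosing its Taylor coefficients in $t$ recursively so that the residual becomes flat on $t=0$. These coefficients are flat on $y=0$, so the trace is unchanged.

Both corrections are flat at the origin. We now have a compactly supported approximate solution whose residual is smooth and flat at $t=0$. It satisfies
$$\|\nabla U^{\rm a}(t)\|_\infty+\|\nabla^2\psi(t)\|_\infty\le C/|t|,\tag{8.2}$$
and its higher derivatives are bounded by powers of $1/|t|$.

### 8.2. Solving backward

**Lemma 13.** *Let $U^{\rm a}$ be an approximate solution with these properties, either near $\bar U^+$ on $y\ge0$ or near $\bar U^-$ on $y\le0$. Then (8.1) has an exact solution $U^{\rm a}+\dot U$ on some interval $[-T,0]$, where $\dot U$ is smooth, compactly supported and flat at $t=0$.*

*Proof.* Use the reversed time $t'=-t$.

On $y\ge0$, impose $\dot p=\bar\varrho\bar c\,\dot u_2$ at $y=0$. This three-dimensional subspace is spanned by the eigenvectors for the positive speeds $v,v,v+c$, and $A_n$ is positive definite on it. On $y\le0$, the matrix $A_n$ is positive definite, and we impose $\dot U=0$ at $y=0$. In reversed time, both conditions are maximal strictly dissipative. We use the standard local existence and continuation theorem for such noncharacteristic quasilinear problems [BS, Ch. 11].

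In the equation for $\dot U$, multiply the residual by a cutoff that vanishes for $t'\le1/n$ and equals $1$ for $t'\ge2/n$. These sources are flat uniformly in $n$. Solve with $\dot U=0$ for $t'\le1/n$, so that all compatibility conditions hold.

Let $E_k(t')$ be the sum of the spatial $L^2$ norms of all space-time derivatives of $\dot U$ of order at most $k$, with $E_{-1}=0$. Let $E_k^{\rm tan}$ be the corresponding symmetrizer norm of the $(t,x)$-derivatives. Assume that $E_7$ is less than a small constant and, if $k>7$, that $E_{k-1}$ is bounded.

Differentiate the equation $k$ times tangentially. In every commutator term, all factors containing $\dot U$, other than one of highest order, are bounded by Sobolev's inequality. By (8.2), derivatives of $\dot U$ of order $k$ have coefficients $O(1/t')$. Derivatives of lower order have coefficients bounded by a power of $1/t'$. Normal derivatives are recovered from the equation. Thus
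$$\frac{d}{dt'}E_k^{\rm tan}\le\frac{C_k}{t'}E_k+C_kt'^{-C_k}E_{k-1}+O(t'^\infty),\qquad E_k\le C_kE^{\rm tan}_k+C_kt'^{-C_k}E_{k-1}+O(t'^\infty).$$
The integrating factor is a power of $t'$. By induction on $k$, we get $E_k=O(t'^\infty)$ uniformly in $n$. This closes the assumption on $E_7$ on an interval independent of $n$. A subsequence converges as $n\to\infty$, and the limit is the required $\dot U$. Its support is compact by finite propagation speed. ∎

### 8.3. Proof of Theorem 4

Apply Lemma 13 downstream to obtain $U^+$. Its trace differs from $\mathcal U(\psi_x,\psi_t)$ by a function flat at $t=0$.

The front is noncharacteristic for the upstream state. By the implicit function theorem, the Rankine–Hugoniot conditions therefore determine the upstream trace from $U^+|_{y=0}$ and $\nabla\psi$. This trace equals $\bar U^-+G(t,x)$, where $G$ is smooth, compactly supported and flat at $t=0$.

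Apply Lemma 13 upstream to the approximate solution $\bar U^-+\varpi(y)G$. The resulting solution $U^-$ has exactly this trace.

Thus $(U^-,U^+,\psi)$ satisfies the Euler equations and the jump conditions exactly. The Lax and entropy inequalities hold because the solution is uniformly close to the planar shock. All corrections made in this section are smooth and flat at the origin, so properties 3 and 4 follow from §7.4. A function flat at $t=0$ in the variables $(t,x,y)$ remains so in the variables $(t,x_1,x_2)$, which gives property 2.

Finally, the Euler equations are invariant under the dilation $(t,x_1,x_2)\mapsto\lambda(t,x_1,x_2)$. The sup norms of $\psi_x$ and $U^\pm-\bar U^\pm$ are as small as we wish when $r_0$ and $T$ are small. A large dilation then makes their first $k$ derivatives small at the initial time, and it only rescales the profile. This gives property 1. ∎

**Proof of Theorem 1.** If $\mathsf g/\mathsf a<1$ and $|\varepsilon|$ is small, the profile of Theorem 3 satisfies (1.5). Theorem 4 gives properties 1–4. Property 5 follows from property 3 by letting $t\to0$. ∎
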